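# Contact structures on spines: uniqueness without stability, and an algorithm for tightness

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

All 3-manifolds are oriented. All contact structures are positive and cooriented.

Benedetti and Petronio [BP, Theorems A and B] proved that a tight contact structure on a closed 3-manifold is determined by its characteristic foliation on a branched standard spine $P$. Their result has two limitations.

- The foliation must be *S-stable*: it has no zeros on the singular set $S(P)$, and its tangencies with $S(P)$ are simple, of index $+1$ and away from the vertices.
- Tightness is a hypothesis. The paper ends by asking how to decide effectively which data on a spine carry a tight structure, and when two such data carry the same one.

### Previous results

Handa and Ishikawa [HI] construct S-stable foliations defined by forms $\beta$ with $d\beta>0$. Ishii, Ishikawa, Koda and Naoe [IIKN] associate a unique contact structure with each positive flow-spine. Neither paper removes S-stability or decides tightness.

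On the effective questions, the best results I know are these.

- Honda [H2] decides tightness, and isotopy of tight structures, on handlebodies.
- Colin, Giroux and Honda [CGH] prove that a closed atoroidal manifold has finitely many tight structures up to isotopy. Their proof does not decide which candidates are tight or isotopic.
- Wand [W] characterizes tightness through open books, with no bound on the number of stabilizations. Baldwin [Ba] decides tightness for genus one open books with connected binding.
- Among closed hyperbolic manifolds, classifications are known for particular families, such as surgeries on the figure-eight knot [CM] and on the Whitehead link [MN].

### New results

The first theorem removes every hypothesis on the foliation, as well as standardness.

**Theorem 1.** *Let $P$ be a compact branched surface in the sense of [BP]. Let $i_j:P\to(M_j,\ker\alpha_j)$, $j=0,1$, be smooth embeddings that induce the same characteristic foliation, so that $i_0^*\alpha_0=g\,i_1^*\alpha_1$ with $g>0$ smooth. After arbitrarily small piecewise smooth isotopies of the embeddings, $i_1\circ i_0^{-1}$ extends to a contactomorphism between neighbourhoods of the images. If the $M_j$ are closed, the images are spines and both structures are tight, then the two contact manifolds are isomorphic.*

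The main theorem answers both effective questions for a large class of closed manifolds.

**Definition.** Let $X$ be compact, with boundary consisting of $k\ge1$ tori and with finite-volume hyperbolic interior. The closed filling $M=X(\mu_1,\dots,\mu_k)$ is *long* if $X$ has a triangulation such that:

- there is one vertex on each boundary torus, and there are no other vertices;
- no tetrahedron has two boundary faces, and no $\mu_i$ is the slope of an edge;
- every normal surface $F$ whose boundary, possibly empty, consists of $|\partial F|$ copies of the $\mu_i$ satisfies
$$-\chi(F)\ge 2|\partial F|.\tag{1}$$

**Theorem 2.** *There is an algorithm which, given a triangulated manifold $M$ that is a long filling, lists each isotopy class of tight contact structures on $M$ exactly once. It also decides whether a finitely presented contact structure on $M$ is tight, and whether two tight ones are isotopic.*

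Finite presentations are defined in §3. They include open books and standard spines equipped with dividing curves, which are the finite form of the data in [BP].

**Theorem 3.**

*(a) For each $X$ there is a finite set of slopes on each cusp such that every filling avoiding these sets is long.*

*(b) For each $v$, all but finitely many closed hyperbolic 3-manifolds of volume at most $v$ are long fillings.*

*(c) For each $v$, one algorithm performs the tasks of Theorem 2 on all closed hyperbolic 3-manifolds of volume at most $v$.*

I do not prove decidability on every closed 3-manifold. The algorithm in (c) uses a finite table depending on $v$, which I do not show how to compute. The algorithm in Theorem 2 uses no table.

### Method

The exterior of a Legendrian 1-skeleton is a handlebody, where Honda's algorithm applies. The difficulty is that an overtwisted disc may appear there only after many stabilizations of the edges. We reduce this infinite problem to a finite one by a confluence argument in the style of Newman's lemma. The passage from dividing curves on a triangulation to normal surfaces is an idea of [CGH]. The main new step is to control the *relations* between destabilizations.

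## 2. Proof of Theorem 1

We use Gray's argument in the following form. Suppose two positive contact forms agree at every point of a compact set $A$. Their linear interpolation is contact near $A$, and its Gray vector field vanishes on $A$. We obtain a contactomorphism near $A$ that fixes $A$ pointwise. Its infinite jet at $a\in A$ depends only on the infinite jets of the forms at $a$.

**Step 1: each region separately.** Choose a vector field $\nu_0$ on $M_0$ positively transverse to $i_0(P)$. Choose a positively transverse field $\nu_1$ along $i_1$, smooth on $P$, with $g\,\alpha_1(\nu_1)=\alpha_0(\nu_0)$.

Such a field exists locally. Away from zeros of the foliation, add a tangent vector to any transverse field. At a zero, $\alpha_j(\nu_j)$ has the sign of $d(i_j^*\alpha_j)$, which is the same for both $j$, so we can rescale. A partition of unity gives $\nu_1$ globally.

Let $E_0(p,t)$ be the time $t$ flow of $\nu_0$ from $i_0(p)$, and put $E_1(p,t)=\exp_{i_1(p)}(t\nu_1)$. Regard each closed region $R$ of $P$ as an abstract surface with corners, and extend the data slightly past $\partial R$. The forms $E_0^*\alpha_0$ and $gE_1^*\alpha_1$ agree at every point of $R\times0$. Gray's argument gives an immersion $G_R$ of a neighbourhood of $R\times0$ into $M_1$, with
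$$G_R(p,0)=i_1(p),\qquad G_R^*\ker\alpha_1=E_0^*\ker\alpha_0 .$$

The smooth sheets through a point of $S(P)$ share an open set whose closure contains that point. So all our data have the same jets on these sheets. Hence the local contactomorphisms $G_R\circ E_0^{-1}$ agree to infinite order along $i_0(S(P))$.

**Step 2: opening the cusps.** Choose a function $\rho$ on $P$ that is smooth on closed regions and vanishes on $S(P)$. We require that, along each edge, its inward derivative on the upper branch exceeds that on the lower branch. In a local model, take $\rho=0$ on the middle plane, the distance from the branch line on the upper half-sheet, and minus that distance on the lower half-sheet. Patch these by a partition of unity, using a single chart near each vertex.

Put
$$i_0^\delta(p)=E_0(p,\delta\rho(p)),\qquad i_1^\delta(p)=G_R(p,\delta\rho(p)).$$
Near an edge, write the two branches as graphs. In both manifolds the perturbation increases the gap between them by at least $c\delta$ times the distance from the edge, where $c>0$ is independent of small $\delta$. Thus the $i_j^\delta$ are embeddings for small $\delta$, isotopic to the $i_j$ by sliding along transverse lines.

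**Step 3: gluing.** For $\delta>0$, the closed regions of $i_0^\delta(P)$ meet at nonzero angles, so they are regularly situated. By the gluing theorem of Łojasiewicz and the extension theorem of Whitney [Ma, Ch. I], there is a smooth map $\psi$ whose jet along each region is that of $G_R\circ E_0^{-1}$.

This map is a local diffeomorphism along $i_0^\delta(P)$ and is injective there, so it is a diffeomorphism nearby. It matches the contact planes at every point of $i_0^\delta(P)$. After rescaling one form, Gray's argument corrects it to a contactomorphism.

In the spine case, restrict this contactomorphism to a regular neighbourhood with convex boundary. The two complements are tight balls. Eliashberg's uniqueness theorem for the ball [El] extends the map over them. ∎

## 3. States

Let $M=X(\mu_1,\dots,\mu_k)$ be long, and let $L\subset M$ be the link of cores. We use two triangulations of $X$.

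- The *material* triangulation is the one in the definition of a long filling.
- The *ideal* triangulation is 1-efficient: its only connected closed normal surfaces with $\chi\ge0$ are the vertex-linking tori. One exists by [GHRS].

In both we truncate the vertices. The faces become hexagons with three long and three short sides. "Edge" always means a long edge.

### Exteriors

Choose longitudes $\lambda_i$. If $L$ is Legendrian, its exterior has two dividing curves of slope $\lambda_i+n_i\mu_i$ on the $i$-th torus. We choose signs so that stabilization raises $n_i$ by one. Write $n=(n_i)$ and $|n|=\sum n_i$. A contact structure $\zeta$ on $X$ with such a boundary is called an *exterior*. It determines a contact structure on $M$.

We only consider $n_i\ge n_0$, where $n_0$ is large. In the material triangulation we take the dividing curves straight, with one through each vertex. Inside the truncation disc we bend that curve, in a way independent of $n$, to pass through the ends of all interior edges. We take $n_0$ so large that any two arcs of boundary edges on one torus, each crossing three consecutive dividing strands, lie in a meridional annulus and can be slid there to be parallel to $\lambda_i$.

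In the ideal triangulation we fix, for each $n$, some position of the dividing curves through the ends of the edges.

### Tubes and cells

Make the interior edges Legendrian. After stabilizing, each edge $e$ has a tube
$$\{x^2+y^2\le1\}\times[0,n_e],\qquad \alpha=\cos(2\pi z)\,dx-\sin(2\pi z)\,dy,$$
in whose coordinates the adjacent faces are vertical half-planes at fixed angles. We position the dividing curves at the ends so that $n_e\ge1$ is an integer. We call $z$ the *height*. Near a boundary edge we use the same model, with $\partial X$ a vertical plane and the interior faces pushed apart into parallel vertical half-planes.

The complement of the tubes in $X$ is a handlebody $H$. Contact structures $\eta$ on $H$ are considered up to isotopy relative to the boundary. The *level* of $\eta$ is $\sum n_e$, summed over interior edges. The interior faces cut $H$ into balls, called *cells*.

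A *state* is a choice of dividing arcs, called *chords*, on the interior faces, which are convex with Legendrian boundary. We also call the dividing arcs on boundary faces chords. Chord ends are spaced $1/2$ apart along an edge. A state is *good* if, after edge rounding, the dividing set $\Gamma$ of each cell is connected. Filling the cells with tight balls, a good state $x$ defines a structure $\eta_x$ on $H$. This structure may be overtwisted.

A *ridge* is an arc on the boundary of a cell running along one of its six edges. Orient a ridge upwards. The *positive direction* across it keeps the cell on the right, as seen from above.

In the model, the contact planes turn clockwise through $2\pi$ per unit of height. On a vertical surface the dividing curves are parallel to the curves of tangency with the contact planes. Therefore a strand crossing a ridge of dihedral angle $\theta$ in the positive direction gains height
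$$(\pi-\theta)/2\pi.\tag{2}$$

### Standard facts

We use Giroux's flexibility theorem and criterion, Legendrian realization and edge rounding freely [Gi, H1]. We also use the following.

**(F1) Bypasses** [H1, H2]. To *dig* a bypass $\gamma$ is to remove a neighbourhood of it. We write $\eta-\gamma$ for the result.

Suppose half of the attaching arc cuts off a half-disc with the dividing set, and the third point of the arc is not on that half-disc. Then digging either is trivial, meaning that it does not change the isotopy class, or creates a contractible dividing curve.

On the boundary of a tight ball there are two types of attaching arcs, which are mirror images.

- Along a *diggable* arc there is a trivial bypass inside the ball. A bypass attached from outside along the same arc disconnects $\Gamma$, and together the two bypasses give an overtwisted disc.
- Along a *blocked* arc there is no bypass inside, and attachment from outside is trivial.

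A *triple* is an arc parallel to an edge that crosses three consecutive strands. An *edge bypass* is a bypass in $H$ attached along a triple. Digging it destabilizes the edge, or destabilizes $L$ if the edge is in $\partial X$. Every destabilization arises in this way. In particular, the triples on a tube are blocked when seen from inside the tube.

**(F2) State traversal** [H2, Theorem 3.1]. A *face move* digs a bypass along a diggable arc in an interior face and attaches it to the cell on the other side. The move *fails* if the new state is not good.

Any two states of a tight $\eta$ are related by face moves. For good $x$, the structure $\eta_x$ is overtwisted exactly when some sequence of face moves from $x$ ends in a failure. Honda states this for one cell, and his proof by isotopy discretization applies to any number of cells. In particular, the tight structures on a handlebody with given convex boundary form a finite computable set.

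**(F3) Stabilization** [FT, DG]. A smooth isotopy between Legendrian links can be followed by a Legendrian isotopy after stabilizing both ends. The proof is local along the isotopy, and applies also to arcs with fixed ends. So two structures on $H$ that give the same structure on $X$, relative to the boundary, have a common stabilization.

**(F4) Effectivity.** A *finite presentation* of a contact manifold consists of a Legendrian graph and convex discs cutting its exterior into tight balls, recorded by their dividing curves. An open book gives one. So does a standard spine with Legendrian singular set and convex regions, with a tight ball as complement.

Subdivision, gluing and stabilization are effective on presentations. Overtwistedness can be *confirmed* by a finite search, and so can an isotopy between tight structures. Indeed, pass to a common subdivision, enumerate stabilizations, and apply (F2) and (F3). These searches do not confirm tightness or non-isotopy.

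## 4. Bypasses along edges

Let $\tau$ be an arc on the boundary of a tight ball, crossing $\Gamma$ successively at $s_1,\dots,s_\ell$. A component of $\Gamma\setminus\tau$ is *regular* if it leaves some $s_i$ in the positive direction and arrives at $s_{i+2}$ from the other side. The *defect* of $\tau$ is the number of components that are not regular.

A trivial bypass move disjoint from $\tau$ alters at most three components, so it changes the defect by at most 3.

**Lemma 4.**

*(a) If all triples along $\tau$ are blocked, the defect is at most 2.*

*(b) If $s_i$ and $s_{i+1}$ are adjacent on $\Gamma$ and $1<i<\ell-1$, then one of the two triples containing both is diggable.*

*(c) Two successive diggable triples have disjoint bypasses, after one of them is pushed slightly off $\tau$.*

*Proof.* Orient $\Gamma$ as $\partial R_+$. Label the points of an attaching arc $p,m,q$, with $pm\subset R_+$ and $mq\subset R_-$. The type of the arc is given by the cyclic order of $(p,m,q)$. Comparing consecutive triples gives the following rule.

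(★) The triples $(s_i,s_{i+1},s_{i+2})$ and $(s_{i+1},s_{i+2},s_{i+3})$ have the same type exactly when $s_{i+3}$ lies on the arc of $\Gamma$ between $s_{i+1}$ and $s_{i+2}$ that misses $s_i$.

Part (b) follows at once.

In (a), the rule forces the circular order $s_1,s_3,s_5,\dots,s_6,s_4,s_2$, and the type fixes its orientation. This is the configuration of a vertical line on a tube, seen from inside. There all but two components are regular.

For (c), let the triples be $\alpha=(s_1,s_2,s_3)$ and $\beta=(s_j,s_{j+1},s_{j+2})$, with all triples between them blocked. Digging $\alpha$ reconnects the three arcs of $\Gamma\setminus\alpha$ and preserves their orientations. So $\beta$ stays diggable if two of its points lie in one of these arcs. We check that they do.

If $j=2$, then (★) puts $s_4$ in the arc between $s_2$ and $s_3$. Push $\beta$ so that its copy of $s_3$ enters that arc.

If $j\ge3$, then $s_4$ is not in that arc. The segments $s_1s_2$ and $s_3s_4$ are disjoint and lie on the same side of $\Gamma$. Hence $s_4$ lies in the arc $I$ between $s_3$ and $s_1$. For $j=3$, push the copy of $s_3$ into $I$. For $j\ge4$, rule (★) puts $s_5,\dots,s_{j+1}$ in $I$ as well. ∎

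**Lemma 5.** *Let $\gamma,\gamma'$ be disjoint edge bypasses on tubes. If they are on the same tube, assume $n_e\ge3$. Then $\eta-\gamma$ and $\eta-\gamma'$ have a common destabilization, or are isotopic, or are both overtwisted. The same holds for $\zeta-\gamma$ and $\zeta-\gamma'$ when both bypasses are on boundary edges, provided $n_i\ge n_0+2$ if they are on the same torus.*

*Proof.* Different tubes or tori give a common destabilization. Otherwise both triples lie on one annulus carrying two dividing helices. Cut it along the vertical line through the first triple, and push the second triple off that line.

After digging $\gamma$, three consecutive strands of the resulting rectangle form one Z-shaped fold. Straightening the fold gives helices with one turn fewer.

If the second triple meets at most one strand of the fold, it is still a triple after straightening, and digging $\gamma'$ is a second destabilization. Otherwise it cuts off a half-disc with the fold. By (F1), digging $\gamma'$ is then trivial or creates a contractible dividing curve.

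The final dividing set distinguishes these three cases, and does not depend on the order of digging. This gives the three alternatives. ∎

**Lemma 6.** *If $\gamma$ is an edge bypass and $\eta-\gamma$ is tight, then $\eta$ has a good state in which a copy of $\gamma$ lies in a cell, along a diggable triple.*

*Proof.* Choose the convex faces so that one of them contains the half-disc $\gamma$. This is possible because every edge meets an interior face. Push a copy of $\gamma$ into an adjacent cell $B$.

The other cells and $B-\gamma$ lie in $\eta-\gamma$, so they are tight. The boundary-parallel chord of the half-disc joins two consecutive points of the attaching triple in $\partial B$. Digging cannot create an additional dividing circle, since $B-\gamma$ is tight. By (F1) it is trivial, so $B$ is tight too. ∎

Fix $K\ge10$. A good state is *deep* if some ridge has defect greater than $K$. The symbol $\bot$ will stand for "overtwisted".

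**Lemma 7.** *Assign to edge bypasses $\gamma$ of $\eta$ values $v(\gamma)$ depending only on $\eta-\gamma$, with $v(\gamma)=\bot$ if $\eta-\gamma$ is overtwisted. Suppose that disjoint bypasses have equal values whenever one of them lies along an edge crossed by more than $K$ strands. Let $x$ be a deep state of $\eta$. Then:*

*(a) $x$ has diggable triples, and they all have the same value $v(x)$;*

*(b) after a successful face move, some diggable triple of the new state has value $v(x)$;*

*(c) if a face move from $x$ fails, then $v(x)=\bot$.*

*Proof.* Let $\tau$ have defect greater than $K$. By Lemma 4(a) and (c), it has diggable triples and they all have one value.

After digging one or two bypasses attached away from $\tau$, its defect still exceeds 2. So there is a bypass along $\tau$, inside its cell, that is disjoint from them.

Apply this to a triple on another ridge to get (a). Apply it to the bypass of a face move to get (b). In a failing move, (F1) gives two bypasses on opposite sides of the face which together give an overtwisted disc. A bypass along $\tau$ disjoint from both has value $\bot$. This proves (c). ∎

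## 5. States of bounded defect

A chord is *normal* if it joins two different long sides of its face. In this section $O(1)$ is a bound computable from $K$ and the fixed data. For the material triangulation it does not depend on $n$.

**Lemma 8.** *Suppose all ridges of a good state have defect at most $K$. Then only $O(1)$ chords are not normal, and there is a normal surface $F$ such that:*

- *$\partial F$ consists of copies of the $\mu_i$, and is empty for the ideal triangulation;*
- *for each normal arc type, the numbers of chords and of arcs of $F$ differ by $O(1)$;*
- *$|\chi(F)|\le|\partial F|+O(1)$.*

*For the ideal triangulation, the same holds if we keep only a subinterval of each edge and the corresponding part of each face. Here at most $K$ chords may leave each retained face, and defects are computed for the shortened ridges.*

*Proof.* **Bands.** There are $O(1)$ chords ending on short sides or leaving the retained part. A chord returning to the same long side gives a non-regular component for an adjacent ridge, so there are $O(1)$ of these too. Thus the normal chords fall into $O(1)$ bands of consecutive parallel chords.

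Consider the points where $\Gamma$ crosses ridges. Call a point *exceptional* if it lies next to a non-normal chord, the side of a band or the end of a ridge, or if it is an endpoint of a non-regular component. There are $O(1)$ exceptional points. Call a point *clean* if no exceptional point lies within 100 steps, taken along $\Gamma$ or along ridges. All but $O(1)$ points are clean.

**The surface.** Follow $\Gamma$ from a clean point until some ridge is met for the second time. This takes at most six steps. By regularity, the second crossing is two places from the first and has the same direction. The strands through these two crossings run through the same bands, both forwards and backwards.

So near a clean point, $\Gamma$ spirals around a normal curve that meets each edge of the tetrahedron at most once. This curve is a triangle or a quadrilateral. Two different quadrilateral types cannot occur in one cell, since their spiralling annuli would cross.

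Give each disc type a weight equal to its number of clean points divided by its number of sides. Up to $O(1)$, these weights account for the chords of each type. So they satisfy the matching equations up to $O(1)$. In the material case, their boundary on the $i$-th torus is $2n_i\mu_i+O(1)$.

Consider the rational cone of nonnegative solutions with these quadrilateral types and with boundary a combination of the $\mu_i$. By Hoffman's bound [Ho], the distance to this cone is at most a computable multiple of the error in its defining relations. Its integer points are $O(1)$-dense in it. An integer point within $O(1)$ of our weights gives $F$.

**The Euler characteristic.** Place the points of $F$ along each edge at spacing $1/2$, with $O(1)$ exceptions. Coorient a normal disc $\Delta$ of $F$. On each ridge it meets, measure height from $\Delta$ in the direction of the coorientation.

For all but $O(1)$ discs, the chords near each side $a$ of $\Delta$ lie in one band. In the positive direction, this band changes relative height by a constant $o(a,\Delta)=O(1)$. The constant does not depend on the coorientation. It changes sign when we pass to the disc on the other side of the face.

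After discarding $O(1)$ more discs, a strand starting near $\Delta$ stays in these bands for a full turn and is regular. So it gains height 1. By (2),
$$\sum_{a\subset\partial\Delta}o(a,\Delta)=1-\sum_{\text{vertices of }\Delta}\frac{\pi-\theta}{2\pi}.$$

The dihedral angles sum to $2\pi$ around interior edges and to $\pi$ along boundary edges. Summed over all discs, the right side is therefore $\chi(F)$. On the left, the interior arcs cancel. Along all but $O(1)$ components of $\partial F$, the boundary terms sum to $\pm1$, because a dividing strand followed once around $\mu_i$ returns two places away. The discarded discs contribute $O(1)$. ∎

## 6. Bounding the twisting of $L$

In this section exteriors are taken up to isotopy through structures with convex boundary. Let $\mathcal C_m$ be the graph whose vertices are $\bot$ and the exteriors with $|n|\le m$. Join each exterior to its stabilizations, and join each overtwisted exterior to $\bot$.

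**Proposition 9.** *There is a computable $m_0$ with the following properties. Every tight structure on $M$ has an exterior in $\mathcal C_{m_0}$. Exteriors in $\mathcal C_{m_0}$ that give isotopic structures on $M$ lie in the same component. Those that give overtwisted structures on $M$ lie in the component of $\bot$.*

*Proof.* Use the material triangulation. We allow a bypass on the $i$-th boundary torus only if $n_i>n_0$. Choose $K\ge10$ larger than the number of strands crossing any boundary edge of a torus with $n_i\le n_0+1$.

If a good state is not deep, Lemma 8 and (1) give
$$2|\partial F|\le-\chi(F)\le|\partial F|+O(1).$$
Since $|\partial F|=2|n|+O(1)$, this bounds $|n|$ by a computable $m_0\ge kn_0$.

Fix $n$ with $m=|n|>m_0$, so that every good state is deep. Write $[\,\cdot\,]$ for components of $\mathcal C_{m-1}$, and $\bot$ also for the component of $\bot$. We construct a function $r$ from structures on $H$ to these components such that:

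1. $r(\eta)=\bot$ if $\eta$ is overtwisted;
2. $r(\eta)=r(\eta-\gamma)$ for each edge bypass on a tube;
3. $r(\eta)=[\zeta-\gamma]$ for each allowed edge bypass on $\partial X$, where $\zeta$ is the exterior given by $\eta$.

Proceed by induction on the level. Let $v(\gamma)$ be the right side of 2 or 3.

We check the hypothesis of Lemma 7. For two bypasses on tubes it follows from Lemma 5 and induction. For two bypasses on $\partial X$ it follows from Lemma 5. If $\gamma$ is on a tube and $\gamma'$ is on $\partial X$, it is property 3 for $\eta-\gamma$.

By Lemma 7 and (F2), $v(x)$ is invariant under face moves, and equals $\bot$ when $\eta_x$ is overtwisted. Define $r(\eta_x)=v(x)$, and define $r=\bot$ on all overtwisted structures. Properties 2 and 3 follow from Lemma 6 if $\eta-\gamma$ is tight. Otherwise both sides are $\bot$. This completes the induction.

By 2 and (F3), $r(\eta)$ depends only on $\zeta$. The interior edges can be chosen to miss any given overtwisted disc or destabilizing bypass in $\zeta$. So, by 1 and 3, all neighbours of $\zeta$ in $\mathcal C_m$ lie in one component of $\mathcal C_{m-1}$. A path can therefore be rerouted around $\zeta$. Repeating this, any path with endpoints in $\mathcal C_{m_0}$ can be pushed into $\mathcal C_{m_0}$.

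By (F3), exteriors giving isotopic structures on $M$ are connected in some $\mathcal C_m$. If the structure on $M$ is overtwisted, some Legendrian realization of $L$ misses an overtwisted disc. This proves the last two assertions.

Finally, let $\zeta$ be tight with $|n|>m_0$. Its states are deep, so we can keep digging along ridges of defect greater than $K$. The level cannot decrease forever, so eventually $L$ destabilizes. This proves the first assertion. ∎

## 7. Bounding the twisting of the edges

Now use the ideal triangulation, and fix $n$ with $|n|\le m_0+k$. We choose all constants uniformly over these finitely many $n$.

States of bounded defect can have arbitrarily large level, because of layers parallel to the cusps. We will shorten these layers, using the fact that they lie in solid tori of $M$.

### Necks and twins

On each end $h$ of an edge, measure height from the cusp. A *neck of width $w$* at a cusp is a choice of integers $a_h\ge1$, one for each end at that cusp, such that:

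- the intervals $J_h=[a_h,a_h+100w]$ are disjoint;
- each face corner at the cusp, between ends $h$ and $h'$, has an *offset* $o$ with $|o|\le w$, such that a chord end at height $a_h+u$ is joined to height $a_{h'}+u+o$ whenever both heights lie in these intervals;
- going once around any truncated vertex at the cusp, in the positive direction and through these chords, $\Gamma$ gains height 1.

A *system* is a collection of disjoint necks, at most one at each cusp. It divides a state into *inner parts*, on the cusp sides, and an *outer part*. The inner level of a neck is $\sum a_h$. The outer level of a system is the level minus all its inner levels.

In a neck, $\Gamma$ is a double spiral around each truncated vertex. Near relative heights $20w$ and $80w$, choose closed curves meeting $\Gamma$ twice, and span them by convex discs in the cell. These discs express the cell as a boundary connected sum of inner, middle and outer pieces. The cell is tight exactly when all pieces are tight. An attaching arc in one piece has the same type in that piece as in the cell, because its cyclic order is the same.

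The middle pieces and the adjoining parts of the tubes contain a torus parallel to the cusp. The contact structure near this torus depends only on $w$ and the offsets. For each value of these data, fix such a torus and make it convex. In $M$ it bounds a solid torus $V$ containing the inner part.

Two good states are *twins* along a system if they have the same necks and outer part, and their corresponding solid tori are tight and isotopic relative to the boundary. The numbers $a_h$ may differ. Twins give isotopic structures on $M$. If one of the solid tori of $x$ is overtwisted, we declare $\bot$ to be the twin of $x$.

Being twins is decidable. By (F2), there is a finite computable list of tight structures on $V$. By (F4), we can find the given structure on this list or confirm that it is overtwisted.

A triple is *clear* of a neck if it is at distance at least 3 from the intervals $J_h$. A face move is clear of it if its arc meets no chord ending in these intervals.

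A clear bypass can be chosen within one inner or outer piece. For a triple, the fold of Lemma 5 lies within height 1 of it, and straightening the fold moves the faces only there. So a clear dig or face move preserves the neck and everything on its other side. This has two consequences.

- An inner operation does not change $V$. It produces a good state unless $V$ is overtwisted.
- An outer operation can be performed on two twins at once. It produces twins or two overtwisted structures on $H$.

### Finding necks

**Lemma 10.**

*(a) Given $K$, there is a computable $w(K)$ with the following property. If all defects are at most $K$, there are heights $t_1,\dots,t_k$ such that $n_e=t_i+t_j+O(1)$ for every edge joining cusps $i$ and $j$. For fixed $w\ge w(K)$, and all but $O(1)$ integers $t\in[0,t_i]$, the choice $a_h=t$ is a neck of width $w$ at cusp $i$. This also holds for a retained part as in Lemma 8.*

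*(b) There is a computable $d_0$ with the following property. Suppose a neck of width $w$ has no clear diggable triple in its inner part. Then its $a_h$ are within a bounded distance of a common number $a$. For fixed $d\ge d_0$, every integer $t\in[0,a]$, except those within a bounded distance of the ends, defines a neck of width $d$. The offsets do not depend on $t$. These distance bounds are computable from $w$ and $d$.*

*Proof.* (a) The surface $F$ of Lemma 8 is closed and has bounded Euler characteristic. Write it as a sum of fundamental surfaces. By 1-efficiency, all but boundedly many summands are vertex-linking tori. Let $2t_i$ be the number of these at cusp $i$.

Each face corner at cusp $i$ is then cut off by $2t_i+O(1)$ chords. The $j$-th has both ends at height $j/2+O(1)$, which bounds the offsets. Away from $O(1)$ heights, the chords at each corner lie in one band and the strands are regular. These are the conditions for a neck.

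(b) Consider chords in the inner part that return to their own edge. By Lemma 4(b), the innermost ones lie next to the cusp or next to the neck. Any other returning chord encloses one of these. So all returning chords lie within a bounded distance of the cusp or of the neck, and the bound at the cusp does not depend on $w$.

Between these two zones, the chords at each face corner form a single band. Its offset is bounded in terms of the returning chords at the cusp and the chords ending on the short side. This bound is $d_0$. The bands also bound the differences between the $a_h$. The gain around each truncated vertex is 1 by Lemma 4(a). ∎

From now on, "deep" refers to $K=10$. Call a good state *shallow* if all its defects are at most 16. Fix $d\ge\max(d_0,w(16))$.

**Lemma 11.** *There are computable $d'\ge d$, $N_1$ and $N_2$ with the following properties. Call a system small if its necks have width $d$ or $d'$ and its outer level is at most $N_1$.*

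*(a) Suppose a neck $\sigma$ of width $d$ has no clear diggable triple in its outer part. Then $\sigma$ and its outer part contain a small system, one of whose solid tori contains that of $\sigma$.*

*(b) Along a neck of width $d$ or $d'$, every good state has a twin that is $\bot$ or has inner level at most $N_2$.*

*Proof.* (a) Keep the part of the state beyond the middle of $\sigma$. Each shortened ridge consists of an arc with only blocked triples, together with boundedly many further points. By Lemma 4(a), its defect is bounded in terms of $d$.

Apply Lemma 10(a), and let $d'$ be the resulting width. At each cusp with large $t_i$, choose a neck near height $t_i$. At the other cusps, keep $\sigma$ if it is there, and otherwise choose no neck. The outer level is bounded.

(b) Assume $V$ is tight. Dig clear inner triples until none is diggable. Lemma 10(b) gives identical nested necks at consecutive heights $t$. They bound tight solid tori $V_t\subset V$ with the same boundary data.

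If there are more such $t$ than tight structures on this solid torus, then $V_t\cong V_{t'}$ relative to the boundary for some $t<t'$. Delete the layers between $t$ and $t'$. The cells are still boundary connected sums of tight pieces, and the class of $V$ is unchanged. Repeat until the inner level is bounded. ∎

### A finite graph

Choose $N\ge N_1+kN_2$ large enough for the two uses of Lemma 10 in the next proof. Let $G_n$ be the following finite computable graph. Its vertices are the tight structures on $H$ of level at most $N$, together with a vertex $\bot$ representing all overtwisted ones. Its edges are the stabilizations, and the twin relations along small systems, that stay within level $N$.

**Proposition 12.** *The map sending a vertex of $G_n$ to its component extends to a computable function $r_n$ on all structures on $H$. It equals $\bot$ on overtwisted structures. It is unchanged by:*

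*(A) stabilizing an edge;*

*(B) passing to a twin along a small system;*

*(C) passing to a twin along a single neck of width $d$.*

*Every structure can be reduced to a vertex of $G_n$ by destabilizations and moves of type (C).*

*Proof.* Write $r=r_n$, and $r(x)=r(\eta_x)$.

**(A) and (B) imply (C), up to any given level.** Take twins along a neck $\sigma$ of width $d$. Dig clear outer triples in both for as long as possible. By (A), their values do not change. Either both become overtwisted, or Lemma 11(a) gives a common small system. In the second case they are twins along it, or both have twin $\bot$, and (B) applies. If the original twin is $\bot$, run the same argument on the single state.

We now construct $r$ by induction on the level $m$. Up to level $N$, (A) and (B) hold by definition. Let $m>N$, and assume (A), (B) and (C) below level $m$.

**Values of reductions.** Give an edge bypass the value $v(\gamma)=r(\eta-\gamma)$. By Lemma 5 and induction, Lemma 7 applies.

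A *test neck* is a neck of width $d$ with all $a_h$ equal and with inner level greater than $N_2$. By Lemma 11(b), a state has a twin $y$ along it which is $\bot$ or has lower level. Give the neck the value $r(y)$. By (C), this does not depend on $y$. We make two observations.

(i) *A diggable triple clear of a test neck has the same value as the neck.* If the triple is inner, digging gives a twin of lower level, or both values are $\bot$. If it is outer, dig it in both $x$ and $y$, and use (A) and (C) below level $m$.

(ii) *Disjoint test necks have the same value.* If they are at the same cusp, a twin along the inner neck is also a twin along the outer one. If they are at different cusps, make both replacements and use (C). If either solid torus is overtwisted, (C) shows that both values are $\bot$.

**Definition of $r$.** For a deep state, Lemma 7 gives a value $v(x)$ common to all diggable triples.

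Let $x$ be shallow. Since $N$ is large, some $t_i$ in Lemma 10(a) is large. Choose ten test necks at that cusp, far apart and below height $t_i/2$. They have one value, by (ii). Every triple and every face move is clear of one of them, and every test neck is disjoint from one of them. By (i) and (ii), all diggable triples and all test necks of $x$ have a common value $v(x)$.

Now consider a face move from $x$. If $x$ is deep, Lemma 7 shows that a successful move preserves $v$, and that a failure forces $v(x)=\bot$.

If $x$ is not deep, choose a test neck clear of the move. A successful move gives a shallow state, since defects change by at most 6. The value of the neck is unchanged: an inner move preserves $V$, and an outer move can also be made in the lower twin. If the move fails, then $V$ or the lower twin is overtwisted, so $v(x)=\bot$.

By (F2), we may therefore define $r(\eta_x)=v(x)$, with $r=\bot$ on all overtwisted structures. Property (A) at level $m$ follows from Lemma 6.

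**Property (B).** Let $x$ have level $m$ and a small system. By Lemma 11(b), it has a twin $y$ along this system which is $\bot$ or has level at most $N$. It suffices to show $r(x)=r(y)$.

If some clear inner triple is diggable, dig it and use induction. Otherwise, since $N$ is large, one inner part has large level. Lemma 10(b) gives a test neck in its middle, clear of every diggable triple. Let $y'$ be a lower twin along this neck.

Then $r(x)=r(y')$. This holds by definition if $x$ is shallow, and by (i) if $x$ is deep. Passing to $y'$ preserves the small system and its solid tori, so $r(y')=r(y)$ by induction. If $y'=\bot$, then $y=\bot$ too.

Finally, each good state above level $N$ has a diggable triple or a test neck. This proves the last assertion, and gives a way to compute $r$. ∎

## 8. Proofs of Theorems 2 and 3

### Proof of Theorem 2

Search for a presentation of $M$ as a filling, with a material and an ideal triangulation as in §3. Condition (1) and 1-efficiency can be checked on the fundamental solutions of finitely many rational cones. The search ends because $M$ is long.

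Take the union of the graphs $G_n$ for $|n|\le m_0+k$, identifying their vertices $\bot$. By (A) and (F3), $r_n$ is a function of the exterior $\zeta$, taken up to isotopy relative to the boundary.

Let $S$ be a positive or negative stabilization of one component of $L$. It acts on exteriors by attaching a fixed basic slice. For each vertex $y$ and each $S$ staying within this range of $n$, join $y$ to a vertex of the component $r(Sy)$. This gives a finite computable graph $\mathcal G$. Let $c(\zeta)$ be the component of $\mathcal G$ containing $r(\zeta)$.

**$c$ is invariant under $S$.** Attaching the slice changes a state only near $\partial X$. It therefore takes twins along a neck of width $d$ to twins, or to two overtwisted structures. Reduce a state of $\zeta$ to a vertex $y$ as in Proposition 12. Applying $S$ to each step gives $r(S\zeta)=r(Sy)$. Hence $c(S\zeta)=c(\zeta)$.

**$c$ does not depend on fixing the boundary.** Suppose two exteriors with $|n|\le m_0$ are isotopic through structures with convex boundary. Relative to the boundary, they differ by nonrotative collars. A basic slice with such a collar attached is again a basic slice of the same sign, and this is unique relative to the boundary [H1]. So the two exteriors agree after one stabilization on each torus, and have the same value of $c$.

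It follows that $c$ is constant on components of $\mathcal C_{m_0}$. By Proposition 9, among exteriors with $|n|\le m_0$:

- every tight structure on $M$ is represented;
- isotopic structures on $M$ give the same component of $\mathcal G$;
- overtwisted structures on $M$ give the component of $\bot$.

Conversely, every edge of $\mathcal G$, and every reduction in Proposition 12, joins isotopic structures on $M$ or joins two overtwisted ones.

The tight isotopy classes on $M$ therefore correspond bijectively to the components of $\mathcal G$ that contain a vertex with $|n|\le m_0$ and do not contain $\bot$. This gives the list.

Given a finitely presented structure, run the searches of (F4) in parallel. One confirms overtwistedness, and the others confirm isotopy to a member of the list. Exactly one succeeds. This decides tightness and identifies the isotopy class of a tight structure. ∎

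### Proof of Theorem 3

(a) By [JR, §5], $X$ has a triangulation with one vertex on each boundary torus, no other vertices and no normal spheres. A tetrahedron with two boundary faces can be peeled off without losing these properties.

We use the average length estimate of Jaco and Rubinstein (see [JS]). Take the finitely many connected two-sided vertex normal surfaces. Let $\ell$ denote the number of intersections with boundary edges. Choose $C>0$ such that
$$\ell(\partial G)\le-C\chi(G)$$
for all those $G$ with $\chi(G)<0$. Exclude the slopes of edges, the slopes of vertex annuli, and all slopes of length at most $2C$.

Let $F$ be normal, with boundary consisting of copies of the $\mu_i$. A multiple of $F$ is a sum of compatible vertex surfaces. The curve $\mu_i$ omits some normal arc type, whereas a trivial normal curve uses all of them. So no summand has a trivial boundary component. Since $\partial X$ is incompressible, no summand is a disc.

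An annular summand would be boundary-parallel, since $X$ is hyperbolic. Its whole boundary would then lie on one torus. By [JS, Proposition 3.7], if two compatible normal surfaces meet a one-vertex torus essentially, and one has its whole boundary there, then their slopes are equal or complementary. Complementary slopes sum to trivial curves, which the omitted arc type rules out. Equal slopes were excluded.

Thus every summand is a torus or has negative Euler characteristic. Adding up,
$$2C\,|\partial F|\le\ell(\partial F)\le-C\chi(F),$$
which is (1).

(b) By the Jørgensen–Thurston theorem [Th, Ch. 5], every infinite sequence of distinct closed hyperbolic 3-manifolds of bounded volume has a subsequence consisting of fillings of one cusped manifold, with every slope tending to infinity. By (a), these fillings are eventually long. So only finitely many manifolds of volume at most $v$ are not long.

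(c) Each of the finitely many exceptions has finitely many tight structures, by [CGH]. Store their presentations in a table. Given $M$, search in parallel for a presentation as a long filling and for a homeomorphism to an exception. Then use Theorem 2 in the first case, and the table together with (F4) in the second. ∎

## References

[Ba] J. Baldwin, *Tight contact structures and genus one fibered knots*, Algebr. Geom. Topol. 7 (2007).

[BP] R. Benedetti, C. Petronio, *Branched spines and contact structures on 3-manifolds*, Ann. Mat. Pura Appl. 178 (2000).

[CGH] V. Colin, E. Giroux, K. Honda, *Finitude homotopique et isotopique des structures de contact tendues*, Publ. Math. IHÉS 109 (2009).

[CM] J. Conway, H. Min, *Classification of tight contact structures on surgeries on the figure-eight knot*, Geom. Topol. 24 (2020).

[DG] F. Ding, H. Geiges, *Handle moves in contact surgery diagrams*, J. Topol. 2 (2009).

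[El] Y. Eliashberg, *Contact 3-manifolds twenty years since J. Martinet's work*, Ann. Inst. Fourier 42 (1992).

[FT] D. Fuchs, S. Tabachnikov, *Invariants of Legendrian and transverse knots in the standard contact space*, Topology 36 (1997).

[GHRS] S. Garoufalidis, C. Hodgson, J. H. Rubinstein, H. Segerman, *1-efficient triangulations and the index of a cusped hyperbolic 3-manifold*, Geom. Topol. 19 (2015).

[Gi] E. Giroux, *Convexité en topologie de contact*, Comment. Math. Helv. 66 (1991).

[HI] S. Handa, M. Ishikawa, *S-stable foliations on flow-spines with transverse Reeb flow*, arXiv:2002.09081.

[Ho] A. Hoffman, *On approximate solutions of systems of linear inequalities*, J. Res. Nat. Bur. Standards 49 (1952).

[H1] K. Honda, *On the classification of tight contact structures I*, Geom. Topol. 4 (2000).

[H2] K. Honda, *Gluing tight contact structures*, Duke Math. J. 115 (2002).

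[IIKN] I. Ishii, M. Ishikawa, Y. Koda, H. Naoe, *Positive flow-spines and contact 3-manifolds*, arXiv:1912.05774.

[JR] W. Jaco, J. H. Rubinstein, *0-efficient triangulations of 3-manifolds*, J. Differential Geom. 65 (2003).

[JS] W. Jaco, E. Sedgwick, *Decision problems in the space of Dehn fillings*, Topology 42 (2003).

[Ma] B. Malgrange, *Ideals of differentiable functions*, Oxford University Press, 1966.

[MN] H. Min, I. Nonino, *Tight contact structures on a family of hyperbolic L-spaces*, arXiv:2311.14103.

[Th] W. Thurston, *The geometry and topology of three-manifolds*, Princeton lecture notes.

[W] A. Wand, *Tightness is preserved by Legendrian surgery*, Ann. of Math. 182 (2015).
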